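\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\d{{\rm d}}\def\tr{{\rm tr}\,}\def\<{\langle}\def\>{\rangle}
\def\vv{\varepsilon}\def\nn{\nabla}
\def\PP{\mathscr P}\def\LL{\mathscr L}\def\F{\mathscr F}\def\QQ{\mathscr Q}
\allowdisplaybreaks
\title{\bf Well-Posedness of the Landau McKean-Vlasov SDE for All Initial Distributions with Finite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the McKean-Vlasov SDE of the spatially homogeneous Landau equation, whose noise is distribution dependent, degenerate and non-Lipschitz. For every exponent $\gamma\in(-2,1]$ and every initial distribution with finite second moment, the SDE is strongly and weakly well-posed and the Landau equation has exactly one weak solution. The solution is locally Lipschitz in the initial distribution for the quadratic Wasserstein distance, away from Dirac measures when $\gamma<0$. Earlier uniqueness results need finite entropy or an a priori bound on the solution when $\gamma<0$, and a higher moment when $\gamma>0$. Propagation of chaos with an algebraic rate is also derived for the whole range $\gamma\in(-2,0)$.
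\end{abstract}

\section{Introduction}

Fix $T>0$, let $W_t$ be a Brownian motion on a complete filtered probability space $(\Omega,\{\F_t\},\P)$, and write $\LL_\xi$ for the law of $\xi$. We consider the McKean-Vlasov SDE
\begin{equation}\label{E}
\d X_t=B(X_t,\LL_{X_t})\d t+\sigma(X_t,\LL_{X_t})\d W_t,\quad t\in[0,T].
\end{equation}
For bounded and uniformly elliptic noise, well-posedness is proved in \cite{CF,Z} when the noise has a H\"older continuous linear functional derivative. Huang and Wang \cite{HW} treat noise which is Lipschitz in a Wasserstein distance, allow a distribution free singular term in the drift, and show that the solution is Lipschitz in the initial distribution; see also \cite{HRW}, and \cite{HRW2} for singular interactions in the drift. For degenerate H\"older noise uniqueness may fail \cite{BNP}.

A basic motivation for distribution dependent noise is the Landau equation, see \cite{Fu,Gu,W}. For $\gamma\in[-3,1]$ and $z\in\R^3$, let
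$$a(z):=|z|^\gamma(|z|^2I-z\otimes z),\qquad b(z):=-2|z|^\gamma z,\qquad a(0):=0,\quad b(0):=0.$$
From now on \eqref{E} is the SDE on $\R^3$ with
$$B(x,\mu):=\int b(x-y)\mu(\d y),\qquad A(x,\mu):=\int a(x-y)\mu(\d y),\qquad \sigma:=A^{1/2}.$$
Its Fokker-Planck equation is the spatially homogeneous Landau equation
\begin{equation}\label{LE}
\partial_tf_t(x)=\frac12{\rm div}\int a(x-y)\{f_t(y)\nn f_t(x)-f_t(x)\nn f_t(y)\}\d y.
\end{equation}
The above results do not apply to it. The noise is unbounded, and it degenerates when $\mu$ is carried by a line through $x$. The kernel $a^{1/2}$ grows superlinearly for $\gamma>0$ and is not Lipschitz for $\gamma<0$. For $\gamma<-1$ the drift has a singularity which moves with the distribution.

The natural state space of \eqref{LE} is the set $\PP_2$ of probability measures with finite energy $\mu(|\cdot|^2)$, equipped with the quadratic Wasserstein distance $\W_2$. For $\gamma=0$ the equation is well-posed in $\PP_2$ \cite{Fu,Gu}, and the solutions are Lipschitz in $\W_2$, as in Tanaka's theorem for Maxwell molecules \cite{T}. For $\gamma\ne0$ less is known.

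When $\gamma\in(0,1]$, uniqueness is proved in \cite{DV} for densities in a weighted $L^2$ space, and in \cite{FGu} for measures with an exponential moment. Fournier and Heydecker \cite{FHe} obtain existence in $\PP_2$, but their uniqueness and stability theorem needs a moment of order $p>2$.

When $\gamma<0$, Fournier and Gu\'erin \cite{FG} prove uniqueness among solutions with
\begin{equation}\label{J}
\int_0^T\sup_x\int|x-y|^\gamma\mu_t(\d y)\d t<\infty .
\end{equation}
For $\gamma\in(-2,0)$ such a solution exists if the initial distribution has finite entropy and enough moments. Weak-strong stability estimates are given in \cite{FHa,Tb}, and the global regularity theorem of \cite{GS} starts from regular densities. To our knowledge, uniqueness for general initial measures has remained open for every $\gamma<0$.

In this paper we remove these restrictions for all $\gamma\in(-2,1]$. Let $\lambda:=2+\gamma>0$, and for $\phi\in C^2(\R^3)$ put
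$$L\phi(x,y):=\frac14\<a(x-y),\nn^2\phi(x)+\nn^2\phi(y)\>+\frac12\<b(x-y),\nn\phi(x)-\nn\phi(y)\>.$$
This function is continuous, and $|L\phi(x,y)|\le C\|\nn^2\phi\|_\infty|x-y|^\lambda$. A weakly continuous family $(\mu_t)_{t\in[0,T]}$ of probability measures is a \emph{weak solution} of \eqref{LE} if
\begin{equation}\label{MO}
\sup_{t\le T}\mu_t(|\cdot|^2)+\int_0^T\mu_t(|\cdot|^\lambda)\d t<\infty,
\end{equation}
\begin{equation}\label{WF}
\mu_t(\phi)=\mu_0(\phi)+\int_0^t\d s\iint L\phi\,\d\mu_s\d\mu_s,\quad \phi\in C_0^2(\R^3),\ t\in[0,T].
\end{equation}
By a cut-off, \eqref{WF} extends to all $\phi\in C^2$ with bounded Hessian. Since $L\phi=0$ for $\phi(x)=x_i$ and $\phi(x)=|x|^2$, the mean and the energy are conserved. In particular $\mu_t$ is continuous in $\W_2$.

A \emph{solution} of \eqref{E} is a continuous adapted process satisfying \eqref{E} whose laws $\mu_t$ satisfy \eqref{MO} and $\int_0^T\iint|b(x-y)|\mu_t(\d x)\mu_t(\d y)\d t<\infty$. The last condition is automatic for $\gamma\ge-1$. By It\^o's formula, these laws form a weak solution of \eqref{LE}. We say that \eqref{E} is \emph{well-posed in} $\PP_2$ if it has a unique solution for every square integrable $\F_0$-measurable $X_0$, and the law of a solution is determined by $\LL_{X_0}$.

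To measure the distance from Dirac measures, let
$$\theta(\mu):=\inf_{x\in\R^3}\int(|x-y|^2\wedge1)\mu(\d y),\qquad \PP_{2,M}:=\{\mu:\ \mu(|\cdot|^2)\le M,\ \theta(\mu)\ge M^{-1}\}.$$
Every $\mu\in\PP_2$ which is not a Dirac measure lies in $\PP_{2,M}$ for some $M\ge1$.

\begin{thm}\label{T1} Let $\gamma\in(-2,0)$.
\begin{enumerate}
\item[$(1)$] For every $\mu_0\in\PP_2$, \eqref{LE} has a unique weak solution $\mu_t$. The SDE \eqref{E} is well-posed in $\PP_2$.
\item[$(2)$] For every $M\ge1$ there is $C=C(\gamma,T,M)$ such that two solutions of \eqref{E} with initial distributions in $\PP_{2,M}$ satisfy
\begin{equation}\label{S1}
\E\Big[\sup_{t\le T}|X_t-\tilde X_t|^2\Big]\le C\,\E|X_0-\tilde X_0|^2.
\end{equation}
Consequently, two weak solutions of \eqref{LE} starting in $\PP_{2,M}$ satisfy
\begin{equation}\label{S2}
\sup_{t\le T}\W_2(\mu_t,\tilde\mu_t)^2\le C\,\W_2(\mu_0,\tilde\mu_0)^2.
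\end{equation}
\item[$(3)$] Unless $\mu_0$ is a Dirac measure, $\mu_t$ has a density with finite entropy for every $t\in(0,T]$.
\end{enumerate}
\end{thm}

For hard potentials the constant depends on the initial distributions only through their energy.

\begin{thm}\label{T2} Let $\gamma\in[0,1]$. Then Theorem $\ref{T1}(1)$ holds. Moreover, \eqref{S1} and \eqref{S2} hold with $C=C(\gamma,T,M)$ for all initial distributions with energy at most $M$.
\end{thm}

Finally we consider the mean field particle system for $\gamma\in(-2,0)$. For $\vv\in[0,1]$ let
$$|z|_\vv:=(|z|^2+\vv^2)^{1/2},\quad a^\vv(z):=|z|_\vv^\gamma(|z|^2I-z\otimes z),\quad b^\vv(z):=-2|z|_\vv^\gamma z,$$
and define $A^\vv,B^\vv,\sigma^\vv,L^\vv$ accordingly. Let $X_0^i$ be i.i.d.\ with law $\mu_0$, and let $W^i$ be independent Brownian motions, independent of these variables. For $\vv>0$ the system
\begin{equation}\label{PS}
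\d X_t^i=B^\vv(X^i_t,\mu^N_t)\d t+\sigma^\vv(X_t^i,\mu^N_t)\d W^i_t,\qquad \mu_t^N:=\frac1N\sum_{j=1}^N\delta_{X^j_t},
\end{equation}
has Lipschitz coefficients by Lemma \ref{L1} below. Let $\bar X^i$ solve \eqref{E} with initial value $X_0^i$ and noise $W^i$.

\begin{thm}\label{T3} Let $\gamma\in(-2,0)$ and $q\ge2$. Assume that $\mu_0(|\cdot|^q)<\infty$ and that $\mu_0$ is not a Dirac measure. Then there is $C=C(\gamma,T,q,\mu_0)$ such that
$$\E\Big[1\wedge\sup_{t\le T}|X_t^1-\bar X_t^1|^2\Big]\le C\big(N^{-1+\frac{2+\gamma}q}+\vv^2\big),\qquad N\ge2,\ \vv\in(0,1].$$
\end{thm}

\paragraph{Remark 1.1.} (1) The cut-off $\vv$ in Theorem \ref{T3} may be arbitrarily small. Finite energy alone gives the rate $N^{\gamma/2}$, and the rate approaches $N^{-1}$ as $q\to\infty$. Systems of the form \eqref{PS} are studied in \cite{F,FHa}. In \cite{FHa} the initial entropy is finite, and a rate is obtained only for $\gamma\in(-1,0)$. For Kac's conservative system with regular initial densities, see \cite{FW}.

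(2) Our results do not cover $\gamma\le-2$, in particular the Coulomb case $\gamma=-3$. The value $-2$ is critical for measures: for the heat flow started at a Dirac measure, \eqref{J} holds exactly when $\gamma>-2$.

\medskip
Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 2, 3 and 4. Matrices carry the Hilbert-Schmidt inner product and norm, and $\|\cdot\|_{op}$ is the operator norm.

\section{Proof of Theorem \ref{T1}}

As observed in \cite{FG}, two coupled solutions separate at the rate $\int|X_t-y|^\gamma\mu_t(\d y)$. We do not bound this rate uniformly in space as in \eqref{J}. We bound its time integral in conditional mean, which is the role of Krylov's estimate in \cite{HW}. Ellipticity is replaced by the inequality
\begin{equation}\label{2D}
2\|A^\vv(x,\mu)\|_{op}\le\tr A^\vv(x,\mu),
\end{equation}
which holds for every $\mu$ because $a^\vv(z)$ is a multiple of a projection of rank two. The singular drift is controlled by testing with a power of the distance between two particles and using that $b$ is odd. This device is borrowed from work on the Keller-Segel equation \cite{FJ,FT}.

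In this section $\gamma\in(-2,0)$ and
$$\beta:=1\wedge\lambda\in(0,1],\qquad \alpha:=2-\beta=1\vee|\gamma|\in[1,2).$$
Positive constants $c,C$ depend only on $\gamma,T,M$. We write $\eqref{E}_\vv$ and $\eqref{LE}_\vv$ for the equations with kernels $a^\vv,b^\vv$, where $\vv\in[0,1]$. The definitions and conservation laws of Section 1 apply to them. Put
$$g^\vv(z):=|z|_\vv^{\gamma/2}z,\quad k(z):=|z|^\gamma1_{\{z\ne0\}},\quad H_\kappa(x,\mu):=\int_{\{y\ne x\}}|x-y|_\kappa^{-\alpha}\mu(\d y),\ \ \kappa\ge0.$$
Considering $|z|\le1$ and $|z|>1$ separately, we have
\begin{equation}\label{EL}
k(z)\le1+|z|^{-\alpha},\qquad |b^\vv(z)|^2\le4|z|^{-\alpha}+4|z|^\lambda,\qquad z\ne0.
\end{equation}

\subsection{Estimates on the coefficients and a Krylov type estimate}

\begin{lem}\label{L1} For $\vv,\vv'\in[0,1]$ and any coupling $\pi$ of $\mu,\mu'\in\PP_2$,
\begin{equation}\label{SQ}
\|\sigma^\vv(x,\mu)-\sigma^{\vv'}(x',\mu')\|^2\le2\int|g^\vv(x-y)-g^{\vv'}(x'-y')|^2\pi(\d y,\d y').
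\end{equation}
Whenever the integrals defining the drifts converge absolutely,
\begin{equation}\label{CO}
\begin{split}
&|x-x'|\,|B^\vv(x,\mu)-B^{\vv'}(x',\mu')|+\|\sigma^\vv(x,\mu)-\sigma^{\vv'}(x',\mu')\|^2\\
&\le C\int\big(|x-x'|^2+|y-y'|^2+|\vv-\vv'|^2\big)\big(k(x-y)+k(x'-y')\big)\pi(\d y,\d y').
\end{split}
\end{equation}
For $\vv>0$, $B^\vv$ and $\sigma^\vv$ are Lipschitz on $\R^3\times(\PP_2,\W_2)$.
\end{lem}

\begin{proof}
We have $a^\vv=Q(g^\vv)$ with $Q(v):=|v|^2I-v\otimes v$. If $\vartheta$ is the angle between $v$ and $v'$, then
$$\|Q(v)^{1/2}-Q(v')^{1/2}\|^2=2|v|^2+2|v'|^2-2|v||v'|(1+\cos^2\vartheta)\le2|v-v'|^2.$$
By Lieb's theorem \cite{L}, $\tr(S^{1/2}S'^{1/2})$ is jointly concave in the nonnegative definite matrices $S,S'$. So $\|S^{1/2}-S'^{1/2}\|^2$ is jointly convex, and \eqref{SQ} follows from Jensen's inequality.

For $p\in[-2,0]$ and $\xi,\xi'\in\R^4$ with $0<|\xi|\le|\xi'|$,
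$$\big||\xi|^p\xi-|\xi'|^p\xi'\big|\le|\xi'|^p|\xi-\xi'|+|\xi|(|\xi|^p-|\xi'|^p)\le3|\xi|^p|\xi-\xi'|.$$
Apply this to $(z,\vv)$ and $(z',\vv')$ with $p=\gamma$ and $p=\gamma/2$. It shows that $b^\vv,g^\vv$ are Lipschitz for $\vv>0$, which gives the last assertion. With $R:=|z-z'|+|\vv-\vv'|$ it also gives
$$|b^\vv(z)-b^{\vv'}(z')|\le6R\{k(z)+k(z')\},\qquad|g^\vv(z)-g^{\vv'}(z')|^2\le9R^2\{k(z)+k(z')\}$$
for $z,z'\ne0$. These bounds are clear if $z=0$ or $z'=0$. Together with \eqref{SQ} they imply \eqref{CO}.
\end{proof}

\begin{lem}\label{L2} A weak solution of $\eqref{LE}_\vv$ with $\mu_0\in\PP_{2,M}$ satisfies $\theta(\mu_t)\ge c$ for $t\le T$.
\end{lem}

\begin{proof}
Fix a smooth $\psi$ with $\psi(x)=|x|^2$ for $|x|\le1$, $\psi(x)=2$ for $|x|\ge2$, and $1\le\psi\le2$ in between. Then $|x|^2\wedge1\le\psi(x)\le2(|x|^2\wedge1)$. So it suffices to bound $\mu_t(\phi)$ from below for $\phi:=\psi(\cdot-x_0)$, uniformly in $x_0$. If $|x_0|\ge1+\sqrt{2M}$, then $\mu_t(\phi)\ge\frac12$ by Chebyshev's inequality. Otherwise we claim that
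\begin{equation}\label{NC}
L^\vv\phi(x,y)\ge-C\{\phi(x)(1+|y|^2)+\phi(y)(1+|x|^2)\}.
\end{equation}
By symmetry, assume $r:=|x-x_0|\le r':=|y-x_0|$. If $r'\le1$ or $r\ge2$, the left side vanishes. If $1<r<2$, then $\phi(x)\ge1$ and $|L^\vv\phi|\le C(1+|y|^2)$. If $r\le1<r'\le4$, then $\phi(y)\ge1$ and $|L^\vv\phi|\le C$. If $r\le1$ and $r'>4$, then $z:=x-y$ has $|z|\ge3$, and
$$L^\vv\phi(x,y)=|z|_\vv^\gamma\big(|z|^2-2\<z,x-x_0\>\big)\ge0.$$
So \eqref{NC} holds. By \eqref{WF}, $\frac{\d}{\d t}\mu_t(\phi)\ge-C\mu_t(\phi)$, whence $\mu_t(\phi)\ge e^{-CT}M^{-1}$.
\end{proof}

We now introduce the test function. Fix a smooth $G:(0,\infty)\to[0,2]$ with $G(r)=r^\beta$ for $r\le1$ and $G(r)=2$ for $r\ge2$. For $0<\kappa<\delta\le1$ let
$$\chi(z):=\delta^\beta G(|z|_\kappa/\delta),\qquad w(z):=|z|_\kappa^{-\alpha}1_{\{z\ne0,\ |z|_\kappa\le2\delta\}}.$$
Then
\begin{equation}\label{X1}
0\le\chi\le2\delta^\beta,\qquad|\nn\chi(z)|\le C|z|w(z),\qquad\|\nn^2\chi(z)\|\le C|z|_\kappa^{-\alpha}.
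\end{equation}
For $|z|_\kappa\le\delta$ we have $\nn^2\chi(z)=\beta|z|_\kappa^{-\alpha}(I-\alpha|z|_\kappa^{-2}z\otimes z)$. Hence for any nonnegative definite $S$ with $2\|S\|_{op}\le\tr S$, and any $z$,
\begin{equation}\label{X2}
\<S,\nn^2\chi(z)\>\ge\Big\{\frac{\beta^2}2w(z)-C\delta^{-\alpha}1_{\{|z|\le2\}}\Big\}\tr S.
\end{equation}
Next,
\begin{equation}\label{X3}
|\nn\chi(z)-\nn\chi(z')|\le C(|z-z'|\wedge\delta)\{w(z)+w(z')\}.
\end{equation}
Indeed, let $|z|\le|z'|$. If $z=0$ or $|z|_\kappa>2\delta$, this follows from \eqref{X1}. Otherwise $w(z)=|z|_\kappa^{-\alpha}$. If $|z-z'|\le|z|_\kappa/2$, we use the bound on $\nn^2\chi$ along the segment. If not, both gradients are at most $C|z|_\kappa w(z)$ because $\alpha\ge1$, and $|z|_\kappa\le2(|z-z'|\wedge\delta)$.

Finally,
\begin{equation}\label{X4}
|b^\vv(z)|\,(|z|_\vv\wedge2\delta)\le C\delta^\beta\{1+\tr a^\vv(z)\}.
\end{equation}
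For $|z|>1$ the left side is at most $2\delta\,\tr a^\vv(z)$. For $|z|\le1$ it is at most $2|z|_\vv^{\gamma+1}(|z|_\vv\wedge2\delta)\le C\delta^\beta$.

Let $\QQ_M:=\{\mu:\mu(|\cdot|^\lambda)\le M,\ \theta(\mu)\ge M^{-1}\}$. For $\mu\in\QQ_M$ write $\Lambda(x):=\tr A^\vv(x,\mu)$. Since $|z|^2\wedge1\le\tr a^\vv(z)\le2|z|^\lambda$,
\begin{equation}\label{LA}
M^{-1}\le\Lambda(x)\le C(1+|x|^\lambda).
\end{equation}
Define
\begin{align*}
I_1(x,\mu)&:=\frac12\int\<A^\vv(y,\mu),\nn^2\chi(x-y)\>\mu(\d y)\\
&\qquad-\frac12\iint\<b^\vv(y-u),\nn\chi(x-y)-\nn\chi(x-u)\>\mu(\d y)\mu(\d u),\\
I_2(x,\mu)&:=\int\Big\{\frac12\<A^\vv(x,\mu),\nn^2\chi(x-y)\>+\<B^\vv(x,\mu),\nn\chi(x-y)\>\Big\}\mu(\d y).
\end{align*}
Note that $I_1(x,\mu)=\iint L^\vv[\chi(x-\cdot)]\d\mu\d\mu$. In each $I_j$, the point $y=x$ contributes the amount
$$D(x,\mu):=\frac\beta2\kappa^{-\alpha}\Lambda(x)\mu(\{x\})$$
to the second order term.

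\begin{lem}\label{L3} There is $\delta_0\in(0,1]$, depending only on $\gamma$ and $M$, such that for $0<\kappa<\delta\le\delta_0$, $\vv\in[0,1]$ and $\mu\in\QQ_M$,
$$I_1\ge cH_\kappa+D-C\delta^{-\alpha},\qquad I_2\ge D-C\delta^\beta H_\vv-C\delta^{-\alpha}\quad\text{on }\{H_\vv<\infty\}\text{ for the latter.}$$
\end{lem}

\begin{proof}
(a) Put $V:=\int\Lambda(y)w(x-y)\mu(\d y)$. By \eqref{2D}, \eqref{X2} and \eqref{LA}, the first term of $I_1$ is at least $D+\frac{\beta^2}4V-C\delta^{-\alpha}$. By \eqref{X3}, symmetry in $(y,u)$, \eqref{X4} and \eqref{LA}, the second term is bounded in absolute value by
$$C\delta^\beta\int(1+\Lambda(y))w(x-y)\mu(\d y)\le C\delta^\beta V.$$
Since $MV\ge H_\kappa(x,\mu)-\delta^{-\alpha}$, the first estimate holds for small $\delta_0$.

(b) Put $V':=\Lambda(x)\int w(x-y)\mu(\d y)$. As $\Lambda(x)\le C(1+|y|^\lambda)$ for $|x-y|\le2$, the second order term of $I_2$ is at least $D+\frac{\beta^2}4V'-C\delta^{-\alpha}$. For the drift, take $u\ne x$ and $y$ with $w(x-y)>0$. If $|x-u|_\vv\ge|x-y|_\kappa$, then \eqref{X1} and \eqref{X4} give
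$$|b^\vv(x-u)|\,|\nn\chi(x-y)|\le C\delta^\beta\{1+\tr a^\vv(x-u)\}w(x-y).$$
If $|x-u|_\vv<|x-y|_\kappa\le2\delta$, the same product is at most
$$C|x-u|_\vv^{\gamma+1}|x-y|_\kappa^{1-\alpha}\le C|x-u|_\vv^{\lambda-\alpha}\le C\delta^\beta|x-u|_\vv^{-\alpha}.$$
Integrating in $u$ and $y$, we bound the drift term by $C\delta^\beta\{V'+H_\vv(x,\mu)\}$. This gives the second estimate for small $\delta_0$.
\end{proof}

\begin{lem}\label{L4} Let $\vv\in[0,1]$ and $\mu_0\in\PP_{2,M}$.
\begin{enumerate}
\item[$(1)$] Any weak solution of $\eqref{LE}_\vv$ satisfies, with the convention $0^{-\alpha}=\infty$,
\begin{equation}\label{K1}
\int_0^T\d t\iint|x-y|^{-\alpha}\mu_t(\d x)\mu_t(\d y)\le C.
\end{equation}
\item[$(2)$] Any solution of $\eqref{E}_\vv$ with laws $\mu_t$ satisfies $\E\sup_{t\le T}|X_t|^2<\infty$ and
\begin{equation}\label{K2}
\E\Big[\int_s^tH_0(X_r,\mu_r)\d r\Big|\F_s\Big]\le C(t-s)^{\beta/2},\qquad0\le s<t\le T.
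\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{L2}, $\mu_t\in\QQ_{M'}$ for some $M'=M'(\gamma,T,M)$, so Lemma \ref{L3} applies. Let $u_t(x):=\int\chi(x-y)\mu_t(\d y)$. By \eqref{WF}, $\partial_tu_t(x)=I_1(x,\mu_t)$. This is continuous in $(t,x)$, since $\mu_t$ is continuous in $\W_2$ and $\lambda<2$.

(1) Take $\delta=\delta_0$. By Lemma \ref{L3} and \eqref{LA},
$$I_1(x,\mu_r)\ge c\int|x-y|_\kappa^{-\alpha}\mu_r(\d y)-C,$$
where the integral now includes $y=x$. As $\chi$ is even, $\mu_t(u_s)=\mu_s(u_t)$. So for $s<t$,
$$\mu_t(u_t)-\mu_s(u_s)=(\mu_t+\mu_s)(u_t-u_s)=\int_s^t(\mu_t+\mu_s)\big(I_1(\cdot,\mu_r)\big)\d r.$$
Insert the lower bound, sum over a partition of $[0,T]$ and let the mesh tend to zero. Since $|\cdot|_\kappa^{-\alpha}$ is bounded and continuous and $0\le u\le2$, we obtain \eqref{K1} with $|x-y|_\kappa$ in place of $|x-y|$. Letting $\kappa\downarrow0$ proves (1).

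(2) By It\^o's formula, $u_t(X_t)-\int_0^t(I_1+I_2)(X_r,\mu_r)\d r$ is a martingale. Lemma \ref{L3} and $H_\vv\le H_0$ give
$$c\,\E\Big[\int_s^tH_\kappa(X_r,\mu_r)\d r\Big|\F_s\Big]\le2\delta^\beta+C(t-s)\delta^{-\alpha}+C\delta^\beta\,\E\Big[\int_s^tH_0(X_r,\mu_r)\d r\Big|\F_s\Big].$$
The last conditional expectation is a.s.\ finite by (1). We let $\kappa\downarrow0$, decrease $\delta_0$ so that the last term is absorbed, and take $\delta=\delta_0\wedge\sqrt{t-s}$. This proves \eqref{K2}. By \eqref{EL} and \eqref{K1}, both coefficients of $X$ are square integrable on $[0,T]\times\Omega$, so $\E\sup_t|X_t|^2<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

We use the following Gronwall lemma. Its main step is a classical inequality for increasing processes with bounded potential, see \cite[Chapter VI]{DM}.

\begin{lem}\label{L5} Let $\d Y_t=\mathfrak b_t\d t+\mathfrak s_t\d W_t$ with $\E\sup_{t\le T}|Y_t|^2<\infty$. Let $K_t\ge0$ be progressively measurable with $\E[\int_s^tK_r\d r|\F_s]\le C_0(t-s)^{\beta/2}$ for $s<t\le T$, and let $\eta_t\ge0$ be deterministic. If
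$$\E\big[|Y_t||\mathfrak b_t|+\|\mathfrak s_t\|^2\big]\le\E[|Y_t|^2K_t]+\eta_t\quad\text{for a.e. }t,$$
then $\E\sup_{t\le T}|Y_t|^2\le C_1(\E|Y_0|^2+\int_0^T\eta_t\d t)$, where $C_1$ depends only on $C_0,\beta,T$.
\end{lem}

\begin{proof}
Fix $s<t$ and let $S_r:=\sup_{[s,r]}|Y|^2$. By It\^o's formula and the BDG inequality, there is a universal $c_0$ such that
$$\E S_t\le2\E|Y_s|^2+c_0\E\int_s^tS_rK_r\d r+c_0\int_s^t\eta_r\d r.$$
For a partition $s=t_0<\dots<t_n=t$, with $S_{t_{-1}}:=0$,
$$\E\sum_{j<n}S_{t_j}\int_{t_j}^{t_{j+1}}K_r\d r=\E\sum_{j<n}(S_{t_j}-S_{t_{j-1}})\int_{t_j}^tK_r\d r\le C_0(t-s)^{\beta/2}\E S_t.$$
By monotone convergence along dyadic partitions, $\E\int_s^tS_rK_r\d r$ obeys the same bound. It remains to divide $[0,T]$ into intervals with $c_0C_0(t-s)^{\beta/2}\le\frac12$ and iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\mu_0$ is a Dirac measure, conservation of the mean and the energy shows that the constant solution is the only one. So we assume $\mu_0\in\PP_{2,M}$.

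(a) Stability. Let $X$ and $\tilde X$ solve $\eqref{E}_\vv$ and $\eqref{E}_{\vv'}$ with the same noise, with laws $\mu_t,\tilde\mu_t$ starting in $\PP_{2,M}$. Put $Y:=X-\tilde X$. Apply \eqref{CO} with $\pi=\LL_{(X_t,\tilde X_t)}$ and take the expectation. The right side becomes an integral against $\pi\otimes\pi$. As $k$ is even, the terms with $|x-x'|^2$ and $|y-y'|^2$ have the same integral. By \eqref{EL} and \eqref{K2}, Lemma \ref{L5} applies with
$$K_t=C\{1+H_0(X_t,\mu_t)+H_0(\tilde X_t,\tilde\mu_t)\},\qquad\eta_t=|\vv-\vv'|^2\,\E K_t.$$
Therefore,
\begin{equation}\label{ST}
\E\sup_{t\le T}|X_t-\tilde X_t|^2\le C\big(\E|X_0-\tilde X_0|^2+|\vv-\vv'|^2\big).
\end{equation}
In particular \eqref{S1} holds, and \eqref{E} has at most one solution for given $X_0$ and $W$.

(b) Existence. For $\vv>0$, $\eqref{E}_\vv$ has Lipschitz coefficients. So it has a unique solution $X^\vv$ with initial value $X_0$, and the law of $X^\vv$ depends only on $\mu_0$. By \eqref{ST}, $X^\vv$ converges in $L^2(\Omega;C([0,T];\R^3))$ to an adapted process $X$ as $\vv\downarrow0$.

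On $[0,T]\times\Omega\times\Omega$ put $Z^\vv_t:=X_t^\vv(\omega)-X_t^\vv(\omega')$, and define $Z_t$ likewise. By \eqref{K1} and Fatou's lemma, $|Z|^{-\alpha}$ is integrable, so $Z\ne0$ a.e. Hence $b^\vv(Z^\vv)\to b(Z)$ in measure. The convergence holds in $L^1$, since $b^\vv(Z^\vv)$ is bounded in $L^2$ by \eqref{EL} and \eqref{K1}. Also $g^\vv(Z^\vv)\to g^0(Z)$ in $L^2$, because $|g^\vv(z)|^2\le|z|^\lambda$. In view of \eqref{SQ}, we may pass to the limit in $\eqref{E}_\vv$. So $X$ solves \eqref{E}, its law depends only on $\mu_0$, and its marginals solve \eqref{LE}. By (a), \eqref{E} is well-posed in $\PP_2$.

(c) Uniqueness for \eqref{LE}. Let $\mu_t$ be any weak solution. By \eqref{EL} and \eqref{K1}, $b(x-y)$ is integrable against $\mu_t(\d x)\mu_t(\d y)\d t$. So \eqref{WF} says that $\mu_t$ solves the linear Fokker-Planck equation with coefficients $A(\cdot,\mu_t)$ and $B(\cdot,\mu_t)$, which are integrable against $\mu_t(\d x)\d t$. The superposition principle \cite{Fi}, \cite[Theorem 2.5]{Tr} states that a weakly continuous probability solution with this integrability is the family of marginals of a weak solution to the associated SDE. Thus $\mu_t=\LL_{X_t}$ for a solution of \eqref{E} on some probability space, and by (b) it is determined by $\mu_0$. Choosing $(X_0,\tilde X_0)$ to be an optimal coupling in \eqref{S1} gives \eqref{S2}.

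(d) Entropy. Krylov's estimate \cite{K} states that an It\^o process in $\R^3$ with drift $B_t$ and diffusion matrix $A_t$, such that $\E\int_0^T(|B_t|+\tr A_t)\d t<\infty$, satisfies
$$\E\int_0^T(\det A_t)^{1/4}F(t,X_t)\d t\le C'\|F\|_{L^4(\R^4)},\qquad F\ge0,$$
with $C'$ independent of $F$. So $(\det A(x,\mu_t))^{1/4}\mu_t(\d x)\d t$ has a density in $L^{4/3}$.

By \eqref{K1} and $\alpha\ge1$, for a.e.\ $t$ the measure $\mu_t$ charges no line. For such $t$, choose $R\ge1$ with $\mu_t(|\cdot|\le R)>0$. For every unit vector $e$,
$$\<A(x,\mu_t)e,e\>\ge(R+|x|)^\gamma\int_{\{|y|\le R\}}{\rm dist}(y,x+\R e)^2\mu_t(\d y)\ge c_t(1+|x|)^{-2},$$
where $c_t>0$ because the covariance matrix of $\mu_t$ restricted to this ball has rank at least two. Hence for a.e.\ $t$, $\mu_t$ has a density $f_t$ with $\int f_t^{4/3}(1+|x|)^{-2}\d x<\infty$. Since $\int f_t(1+|x|)^2\d x<\infty$, Schwarz's inequality gives $f_t\in L^{7/6}$, so the entropy is finite. Finally, by \cite{V}, each density with finite energy and entropy is the initial value of a weak solution whose entropy stays below the initial one. By uniqueness, the entropy of $\mu_t$ is finite for all $t>0$.
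\end{proof}

\section{Proof of Theorem \ref{T2}}

Now $\gamma\in[0,1]$, and the difficulty comes from fast particles. We show that a coupled pair of fast particles contracts at the same order of rate at which it perturbs the others. So it suffices to give fast particles a large but bounded weight. Weighted transport costs for \eqref{LE} were introduced in \cite{FHe}, where the weight is unbounded and requires a moment of order $p>2$.

Let $g(z):=|z|^{\gamma/2}z$ and $\rho(x,x'):=(1+|x|^2+|x'|^2)^{1/2}$. The proof of \eqref{SQ} is valid for $\gamma\ge0$ and $\vv=\vv'=0$.

\begin{lem}\label{L6} For $x,x',y,y'\in\R^3$ let $z=x-y$, $z'=x'-y'$, $\Delta=x-x'$, $\Delta_*=y-y'$, $\rho=\rho(x,x')$ and $\rho_*=\rho(y,y')$. Then
\begin{align*}
2\<\Delta,b(z)-b(z')\>+2|g(z)-g(z')|^2&\le\Big(\rho_*^\gamma-\frac{\rho^\gamma}{32}\Big)|\Delta|^2+23(\rho^\gamma+\rho_*^\gamma)|\Delta_*|^2,\\
2|g(z)-g(z')|^2&\le9(\rho^\gamma+\rho_*^\gamma)(|\Delta|^2+|\Delta_*|^2).
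\end{align*}
\end{lem}

\begin{proof}
Let $h(z):=|z|^\gamma z$, $\zeta:=z-z'=\Delta-\Delta_*$, $J:=\int_0^1|z'+s\zeta|^\gamma\d s$ and $P:=\<\zeta,h(z)-h(z')\>$. The symmetric matrices $\nn h(v)$ and $(\nn g(v))^2$ have common eigenvectors, with eigenvalues $|v|^\gamma(1,1,1+\gamma)$ and $|v|^\gamma(1,1,(1+\frac\gamma2)^2)$ respectively. Since $(1+\frac\gamma2)^2\le\frac98(1+\gamma)$, integration along the segment gives
$$J|\zeta|^2\le P\le2J|\zeta|^2,\qquad|h(z)-h(z')|\le2J|\zeta|,\qquad|g(z)-g(z')|^2\le\frac98P.$$
As $b=-2h$, the left side of the first inequality is at most
$$-\frac74J|\zeta|^2+8J|\zeta||\Delta_*|\le J\Big(-|\zeta|^2+\frac{64}3|\Delta_*|^2\Big)\le J\Big(-\frac12|\Delta|^2+23|\Delta_*|^2\Big).$$
Also $2|g(z)-g(z')|^2\le9J(|\Delta|^2+|\Delta_*|^2)$. It remains to see that
$$\frac1{16}\rho^\gamma-2\rho_*^\gamma\le J\le\rho^\gamma+\rho_*^\gamma.$$
This follows from the subadditivity of $r^\gamma$, from $\rho^\gamma\le1+2(|x|\vee|x'|)^\gamma$, and from the fact that $|x'+s\Delta|\ge\frac12(|x|\vee|x'|)$ for $s$ in an interval of length $\frac14$.
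\end{proof}

\begin{lem}\label{L7} A weak solution of \eqref{LE} with energy at most $M$ satisfies $\int_0^T\mu_t(|\cdot|^\lambda)\d t\le C$.
\end{lem}

\begin{proof}
Take $\phi(x)=(1+|x|^2)^{1/2}$. Then $|\nn\phi|\le1$ and $\nn^2\phi\ge(1+|x|^2)^{-3/2}I$. Since $1+\gamma\le2$ and $\mu_t(|\cdot|\le\sqrt{2M})\ge\frac12$,
$$\iint L\phi\,\d\mu_t\d\mu_t\ge\iint\Big\{\frac{|x-y|^\lambda}{(1+|x|^2)^{3/2}}-2|x-y|^{1+\gamma}\Big\}\mu_t(\d x)\mu_t(\d y)\ge c\mu_t(|\cdot|^\lambda)-C.$$
We conclude by \eqref{WF} and $\mu_T(\phi)\le\sqrt{1+M}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Stability. Let $X,\tilde X$ be two solutions with the same noise and energy at most $M$. Put $\Delta_t:=X_t-\tilde X_t$, $\rho_t:=\rho(X_t,\tilde X_t)$, $M_1:=1+2M\ge\E\rho_t^2$, and
$$u_t:=\E|\Delta_t|^2,\qquad v_t:=\E[\rho_t^\gamma|\Delta_t|^2],\qquad m_t:=\E\rho_t^\lambda.$$
Then $v_t\le2m_t$, and $\int_0^Tm_t\d t\le C$ by Lemma \ref{L7}. Let $\Sigma_t$ be the difference of the two noise coefficients, and let $\Gamma_t$ be the drift of $|\Delta_t|^2$. By \eqref{SQ} and Lemma \ref{L6},
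\begin{equation}\label{GA}
\Gamma_t\le\Big(M_1-\frac{\rho_t^\gamma}{32}\Big)|\Delta_t|^2+23(\rho_t^\gamma u_t+v_t),\qquad\E\|\Sigma_t\|^2\le18(v_t+M_1u_t).
\end{equation}

Let $\ell:=32\cdot65$ and $R:=\sqrt{\ell M_1}$. Take a smooth $\psi:\R^6\to[1,\ell]$ with $\psi=1$ on $\{\rho\le R\}$ and $\psi=\ell$ on $\{\rho\ge2R\}$, and put $\Psi_t:=\psi(X_t,\tilde X_t)$. Then
$$\E\Psi_t\le1+\ell\,\P(\rho_t>R)\le2,\qquad\E[\Psi_t\rho_t^\gamma|\Delta_t|^2]\ge\ell v_t-Cu_t.$$
The derivatives of $\psi$ are supported in $\{\rho\le2R\}$, where the drifts and the diffusion matrices of $X$ and $\tilde X$ are bounded by $Cm_t$. So the drift of $\Psi_t$ and $\frac{\d}{\d t}\<\Psi\>_t$ are bounded by $Cm_t$, and
$$\frac{\d}{\d t}\big\<\Psi,|\Delta|^2\big\>_t\le\|\Sigma_t\|^2+Cm_t|\Delta_t|^2.$$
We apply It\^o's formula to $\Psi_t|\Delta_t|^2\ge0$. The resulting upper bound on its drift is integrable on $[0,T]\times\Omega$. So localization, Fatou's lemma and \eqref{GA} yield
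$$u_t\le\E[\Psi_t|\Delta_t|^2]\le\ell u_0+\int_0^t\Big\{Cm_su_s+\Big(46+18-\frac\ell{32}\Big)v_s\Big\}\d s.$$
The coefficient of $v_s$ equals $-1$. By Gronwall's inequality, $\sup_tu_t+\int_0^Tv_t\d t\le Cu_0$. Combining this with \eqref{GA}, the BDG inequality and $|\Delta_t|\le\sqrt2\rho_t$, we get
\begin{equation}\label{SH}
\E\sup_{t\le T}|\Delta_t|^2+\int_0^T\E|\Delta_t|^\lambda\d t\le C\,\E|\Delta_0|^2.
\end{equation}

(b) From \eqref{LE} to \eqref{E}. Let $\mu_t$ be a weak solution of \eqref{LE}. By \eqref{MO} and the superposition principle, the SDE with coefficients $B(\cdot,\mu_t)$ and $\sigma(\cdot,\mu_t)$ has a weak solution with marginals $\mu_t$. These coefficients are locally Lipschitz, uniformly in $t$, by \eqref{SQ} and the proof of Lemma \ref{L6}. By the Yamada-Watanabe theorem this SDE is unique in law, and has a strong solution for any $X_0$ with law $\mu_0$. That solution has marginals $\mu_t$, so it solves \eqref{E}. Now \eqref{SH} implies \eqref{S1}, \eqref{S2} and all the uniqueness assertions. It remains to construct a weak solution of \eqref{LE}.

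(c) Existence. This is known from \cite{FHe}, and it also follows from \eqref{SH}. For a smooth compactly supported initial density there is a weak solution with bounded moments of all orders \cite{DV}; for $\gamma=0$ the coefficients are Lipschitz. Choose variables $X_0^n$ with such densities, converging in $L^2$ to a variable with law $\mu_0$. Let $X^n$ be the solutions given by (b). By \eqref{SH}, they converge in $L^2(\Omega;C([0,T];\R^3))$ and in $L^\lambda([0,T]\times\Omega)$. As $L\phi$ is continuous and bounded by $C|x-y|^\lambda$, the laws of the limit satisfy \eqref{MO} and \eqref{WF}.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We return to the notation of Section 2, and constants may now depend on $q$ and $\mu_0$. Let $\mu_t$ be the solution of \eqref{LE}, and put
$$\bar\mu_t^N:=\frac1N\sum_j\delta_{\bar X_t^j},\qquad\Delta^i:=X^i-\bar X^i,\qquad r_N:=N^{-1+\lambda/q}.$$
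By \eqref{EL}, $|B(x,\mu_t)|+\|\sigma(x,\mu_t)\|\le C\{1+|x|+H_0(x,\mu_t)\}$, and in fact $\|\sigma(x,\mu_t)\|\le C(1+|x|)$. By \eqref{K2} and Khasminskii's lemma, $\int_0^TH_0(\bar X^1_t,\mu_t)\d t$ has moments of all orders. So the BDG and Gronwall inequalities give
\begin{equation}\label{MQ}
\E\sup_{t\le T}|\bar X_t^1|^q<\infty.
\end{equation}
We first estimate the sampling errors
$$E^b_t:=B(\bar X_t^1,\bar\mu_t^N)-B(\bar X^1_t,\mu_t),\qquad E^\sigma_t:=\sigma(\bar X_t^1,\bar\mu_t^N)-\sigma(\bar X^1_t,\mu_t).$$

\begin{lem}\label{L8} $\int_0^T\E\big[|E^b_t|^2+\|E^\sigma_t\|^2\big]\d t\le Cr_N$.
\end{lem}

\begin{proof}
Let $Z_j:=\bar X^1_t-\bar X^j_t$ for $j\ge2$. Given $\bar X^1_t$, these are i.i.d. So $\E|E^b_t|^2\le N^{-1}\E|b(Z_2)|^2$, whose time integral is at most $C/N$ by \eqref{EL} and \eqref{K1}.

For the noise we use two facts about nonnegative definite matrices. First, if $S'\le S$, then $S'^{1/2}\le S^{1/2}$, and so
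\begin{equation}\label{M1}
\|S^{1/2}-S'^{1/2}\|^2\le\tr(S-S').
\end{equation}
Second, let $\bar\xi$ be the average of $n$ i.i.d.\ such matrices $\xi_j$, with mean $S$ and $\|\xi_j\|_{op}\le R$. Then
\begin{equation}\label{M2}
\E\|\bar\xi^{1/2}-S^{1/2}\|^2\le3R/n.
\end{equation}
To see this we may restrict to the range of $S$. The matrix $U:=\bar\xi^{1/2}-S^{1/2}$ solves $\bar\xi^{1/2}U+US^{1/2}=\bar\xi-S$. Taking entries between eigenbases of $\bar\xi$ and $S$, we find $\|U\|\le\|(\bar\xi-S)S^{-1/2}\|$. Hence $\E\|U\|^2\le n^{-1}\E\,\tr(S^{-1}\xi_1^2)\le3R/n$.

Apply \eqref{M2}, conditionally on $\bar X_t^1$, to $\xi_j:=a(Z_j)1_{\{|Z_j|^\lambda\le R\}}$ with $n=N-1$. Use \eqref{M1} for the truncation and for the factor $(N-1)/N$. By \eqref{MQ},
$$\E\|E_t^\sigma\|^2\le C\Big\{\frac{1+R}N+\E\big[|Z_2|^\lambda1_{\{|Z_2|^\lambda>R\}}\big]\Big\}\le C\Big\{\frac{1+R}N+R^{1-q/\lambda}\Big\}.$$
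Taking $R=N^{\lambda/q}$ finishes the proof.
\end{proof}

By Lemma \ref{L2}, $\theta_0:=\inf_{t\le T}\theta(\mu_t)>0$. Let $\tau$ be the minimum of $T$ and the first time at which one of the following holds:
\begin{equation}\label{TA}
\begin{split}
&\frac1N\sum_i|\Delta_t^i|^2\ge\Big(\frac{\theta_0}8\Big)^2,\qquad\bar\mu_t^N(|\cdot|^\lambda)\ge1+\E\sup_{s\le T}|\bar X_s^1|^\lambda,\\
&F_t:=\sup_x\big|(\bar\mu_t^N-\mu_t)(|x-\cdot|^2\wedge1)\big|\ge\frac{\theta_0}4.
\end{split}
\end{equation}
For $t<\tau$ we have $\theta(\mu_t^N)\ge\theta_0/2$, and the $\lambda$-th moments of $\mu_t^N$ and $\bar\mu_t^N$ are bounded. So there is $M$, independent of $N$ and $\vv$, such that $\mu_t^N,\bar\mu_t^N,\mu_t\in\QQ_M$ for $t<\tau$.

\begin{lem}\label{L9} For $0\le s<t\le T$,
$$\E\Big[\int_s^t1_{\{r<\tau\}}\big\{H_0(X^1_r,\mu^N_r)+H_0(\bar X^1_r,\bar\mu^N_r)\big\}\d r\Big|\F_s\Big]\le C(t-s)^{\beta/2}.$$
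\end{lem}

\begin{proof}
(a) By It\^o's formula, the drift of $\frac1N\sum_j\chi(X_r^1-X_r^j)$ is
$$(I_1+I_2)(X^1_r,\mu^N_r)-\frac\beta N\kappa^{-\alpha}\,\tr A^\vv(X^1_r,\mu_r^N).$$
The subtracted term removes the contribution of $j=1$, and it is at most $2D(X^1_r,\mu^N_r)$. For $\kappa\le\vv$ we have $H_\vv\le H_\kappa<\infty$. So by Lemma \ref{L3}, for small $\delta_0$ and $r<\tau$, the drift is at least $cH_\kappa(X_r^1,\mu_r^N)-C\delta^{-\alpha}$. We integrate over $[s\wedge\tau,t\wedge\tau]$, take the conditional expectation, let $\kappa\downarrow0$ and choose $\delta=\delta_0\wedge\sqrt{t-s}$. This proves the bound for the first term.

(b) Let $j\ne1$ and $z=\bar X^1_r-\bar X^j_r$. Write $\Lambda_i,B_i,H^i$ for $\tr A,B,H_0$ evaluated at $(\bar X_r^i,\mu_r)$. By \eqref{X1}, \eqref{X2} and \eqref{LA}, the drift of $\chi(\bar X^1_r-\bar X^j_r)$ is at least
$$\frac{\beta^2}4(\Lambda_1+\Lambda_j)w(z)-C\delta^{-\alpha}(1+|\bar X_r^j|^\lambda)-C(|B_1|+|B_j|)|z|w(z).$$
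Now $|z|^2w(z)\le2$, and $|B_i|^2\le4H^i+2\Lambda_i$ by \eqref{EL}. So by Young's inequality and $\Lambda_i\ge M^{-1}$, this drift is at least
$$c|z|_\kappa^{-\alpha}1_{\{z\ne0\}}-C\delta^{-\alpha}(1+|\bar X_r^j|^\lambda)-C(H^1+H^j).$$
We average over $j$, apply \eqref{K2} to $H^1$ and $H^j$, and conclude as in (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $Y_t:=\Delta^1_{t\wedge\tau}$, with drift $\mathfrak b_t$ and noise coefficient $\mathfrak s_t$. Apply \eqref{CO} to the coupling $\frac1N\sum_j\delta_{(X_t^j,\bar X^j_t)}$. Then $|Y_t||\mathfrak b_t|+\|\mathfrak s_t\|^2$ is at most
$$1_{\{t<\tau\}}\frac CN\sum_j\big(|\Delta_t^1|^2+|\Delta_t^j|^2+\vv^2\big)\big\{k(X_t^1-X_t^j)+k(\bar X_t^1-\bar X_t^j)\big\}+|Y_t|^2+|E_t^b|^2+2\|E_t^\sigma\|^2.$$
The pairs $(X^i,\bar X^i)$ are exchangeable and $\tau$ is a symmetric function of them. So $|\Delta^j_t|^2$ may be replaced by $|\Delta_t^1|^2$ under the expectation. By Lemma \ref{L9}, Lemma \ref{L5} applies with
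$$K_t=C+C1_{\{t<\tau\}}\{H_0(X^1_t,\mu^N_t)+H_0(\bar X^1_t,\bar\mu^N_t)\},\qquad\eta_t=\vv^2\E K_t+\E[|E_t^b|^2+2\|E_t^\sigma\|^2].$$
Together with Lemma \ref{L8}, this gives
\begin{equation}\label{PF}
\E\sup_{t\le\tau}|\Delta_t^1|^2\le C(r_N+\vv^2).
\end{equation}

It remains to show that $\P(\tau<T)\le C(r_N+\vv^2)$. By \eqref{PF} and exchangeability, the first condition in \eqref{TA} holds at time $\tau$ with probability at most $C(r_N+\vv^2)$.

For the second condition, the variables $\sup_s|\bar X_s^i|^\lambda$ are i.i.d.\ with a finite moment of order $p:=2\wedge(q/\lambda)>1$. By the von Bahr-Esseen inequality \cite{BE}, their average exceeds its mean by at least $1$ with probability at most $CN^{1-p}\le Cr_N$.

For the third condition, the maps $\omega\mapsto|x-\omega_t|^2\wedge1$ on the path space are bounded and Lipschitz, uniformly in $(t,x)$. So $\E\sup_tF_t\to0$ by the law of large numbers for the empirical measure of the paths $\bar X^i$. Changing one path changes $\sup_tF_t$ by at most $1/N$, so its variance is at most $1/N$ by the Efron-Stein inequality. Hence $\P(\sup_tF_t\ge\theta_0/4)\le C/N$. This completes the proof.
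\end{proof}

\end{document}
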